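\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}[section]
\newtheorem{cor}[lm]{Corollary}
\newtheorem{prop}[lm]{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\p}{\mathfrak p}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Sums and products with few prime factors]{The Sum-Product Conjecture for Numbers with Few Prime Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
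We prove the Erd\H{o}s--Szemer\'edi conjecture $\max\{|A+A|,|AA|\}\ge N^{2-o(1)}$, and its many-fold form, for sets of $N$ integers having $o(\log N)$ prime factors each. The exponent $2$ also holds for products of translates. The results extend to number fields of degree $o(\log N)$, and in that generality the range is best possible.
\end{abstract}

\maketitle

\section{Introduction}

For finite sets $A,B\subset\CC$, put
\[
A+B:=\{a+b:a\in A,\ b\in B\},\qquad AB:=\{ab:a\in A,\ b\in B\}.
\]
We write $A+d$ for $A+\{d\}$, and $hA$ and $A^{(h)}$ for the $h$-fold sumset and product set. The central problem about these sets is the following.

\begin{conj}[Erd\H{o}s--Szemer\'edi \cite{ES}]\label{cES}
For each fixed $h\ge2$, every set $A$ of $N$ integers satisfies
\[
\max\{|hA|,|A^{(h)}|\}\ge N^{h-o(1)}.
\]
\end{conj}

For $h=2$, Elekes \cite{E} obtained the exponent $5/4$ and Solymosi \cite{So} the exponent $4/3$. Later work has gone slightly beyond $4/3$; see \cite{Cu,ZWZ}. These arguments apply to all real sets. For real sets the conjecture is false: Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} found counterexamples in number fields of degree comparable to $\log N$.

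The picture for products of translates is similar. Stevens and Warren \cite{SW} proved
\[
\max\{|AA|,|(A+1)(A+1)|\}\ge N^{49/38-o(1)}.
\]
Fang, He and Zhu \cite{FHZ} studied how many translations are needed to force a nearly quadratic product set, and showed that $|(A+a)(A+a)|\gtrsim N^{5/3}$ for some $a\in A$. By \cite{RSW,FHZ}, even $N^{\alpha}$ translations with $\alpha<1$ need not suffice for real sets.

Szemer\'edi asked what can be proved when each element of $A\subset\Z$ has at most $k$ distinct prime factors. Hanson, Rudnev, Shkredov and Zhelezov \cite{HRSZ} reached the exponent $5/3$ for $k\le(\log N)^{1-\epsilon}$. An example of Balog and Wooley \cite{BW} shows that this is the limit of their energy method. Agrawal, Bloom and Petridis \cite{ABP} obtained $12/7$, and $(2h+1)/3$ for $h$-fold sums and products, in the range $k=o(\log N/\log\log N)$. In another direction, Lemley and Chew \cite{LC} proved the exponent $2$ for sets of the shape used in \cite{BSSZ} when the number field is fixed; see also \cite{ZZW} on near-quadratic estimates in fixed number fields.

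Our first result gives the conjectured exponent in Szemer\'edi's problem.

\begin{thm}\label{tZ}
Let $A$ be a set of $N\ge2$ nonzero integers, each with at most $k\ge1$ distinct prime factors. Then
\[
\max\{|A+A|,|AA|\}\ge N^2\,2^{-C\sqrt{k\log N}}.
\]
In particular, the maximum is $N^{2-o(1)}$ whenever $k=o(\log N)$.
\end{thm}

Nothing is assumed about the size of the primes or of their exponents. To state the general form, we need a definition. For a number field $K$ and $x\in K^\times$, let $\omega_K(x)$ be the number of prime ideals $\p$ with $v_\p(x)\ne0$.

\begin{defn}
A finite set $G\subset\CC^\times$ is \emph{$k$-sparse} if it lies in a number field $K\subset\CC$ such that $[K:\Q]+\omega_K(g)\le k$ for all $g\in G$.
\end{defn}

\begin{thm}\label{tK}
Let $A$ be $k$-sparse, with $|A|=N\ge2$. For every $h\ge2$ and every $d\in\CC^\times$,
\begin{enumerate}
\item $\max\{|hA|,|A^{(h)}|\}\ge N^h\,2^{-Ch^2\sqrt{k\log N}}$;
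\item $\max\{|AA|,|(A+d)(A+d)|\}\ge N^2\,2^{-C\sqrt{k\log N}}$;
\item $|A(A+d)|\ge N^2\,2^{-C\sqrt{k\log N}}$.
\end{enumerate}
\end{thm}

The constant does not depend on the field. Part (i) contains Theorem~\ref{tZ}, and proves Conjecture~\ref{cES} for every $h$ when $k=o(\log N)$. Part (ii) says that, for such sets, the two translations $0$ and $d$ already give the exponent sought in \cite{FHZ}.

Both the error term and the range of $k$ are sharp in the following sense.

\begin{thm}\label{tS}
\begin{enumerate}
\item There are arbitrarily large sets $A$ of $N$ positive integers, each with at most two distinct prime factors, such that
\[
\max\{|A+A|,|AA|\}\lesssim N^2\,2^{-\frac12\sqrt{\log N}}.
\]
\item For every $\delta>0$ there are $c>0$ and arbitrarily large $(\delta\log N)$-sparse sets $A\subset\R$ of size $N$ with $\max\{|A+A|,|AA|\}\le N^{2-c}$.
\end{enumerate}
\end{thm}

The sets in (ii) are those of \cite{BSSZ}.

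We do not settle Conjecture~\ref{cES} for all sets of integers. However, the method gives a bound for every set, in which only the primes dividing a fixed proportion of the elements are counted.

\begin{thm}\label{tP}
Let $K\subset\CC$ be a number field, let $A\subset K^\times$ have size $N\ge2$, and let $0<\delta<1$. Let $S$ be the set of prime ideals $\p$ such that $v_\p(a)\neq0$ for more than $\delta N$ elements $a\in A$, and put $r=[K:\Q]+|S|$. Then
\[
\max\{|A+A|,|AA|\}\ge N^{2-60\sqrt{r/\log N}-14/\log(1/\delta)}.
\]
The same holds with $A+A$ replaced by $(A+d)(A+d)$, for any $d\in\CC^\times$.
\end{thm}

Thus, if a large set $A\subset\Z\setminus\{0\}$ has $\max\{|A+A|,|AA|\}\le N^{2-\epsilon}$, then there are $\gtrsim\epsilon^2\log N$ primes, each of which divides more than $2^{-28/\epsilon}N$ of its elements. In particular, the case $h=2$ of Conjecture~\ref{cES} holds as soon as $\gcd(a,b)$ has $o(\log N)$ distinct prime factors on average over $a,b\in A$.

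Theorem~\ref{tK} comes from a dichotomy for three sets, two of which are arbitrary.

\begin{thm}\label{tD}
Let $A,B,G\subset\CC^\times$ be nonempty sets with at most $N$ elements each, where $N\ge2$. Suppose that $G$ is $k$-sparse, and put $\Lambda=2^{65\sqrt{k\log N}}$. Then at least one of the following holds.
\begin{enumerate}
\item $|AG|\ge|A||G|/\Lambda$.
\item $|A+B|\ge|A||B|/\Lambda$, and $|(A+d)B|\ge|A||B|/\Lambda$ for every $d\in\CC^\times$.
\end{enumerate}
\end{thm}

\begin{rmk}
Take $G=\{1,2,\dots,2^{J-1}\}$ and $A=GP$, where $P\subset\CC^\times$ is any finite set. Then $|AG|\le2|A|$. Hence $|A+A|\ge|A|^{2-o(1)}$ as soon as $J\ge|A|^\epsilon$ for a fixed $\epsilon>0$, whatever $P$ is.
\end{rmk}

Here is the idea of the proof, for one prime $p$. If $A+A$ is small, then a typical line $y=z(t-x)$, with $z\in A$ and $t=a+b\in A+A$, contains many points $(b,az)$ of the grid $A\times AA$. These are essentially the lines of Elekes \cite{E}. The $p$-adic size of the slope is a ratio of a vertical and a horizontal distance. We attach to each element of a finite set a short list of distances, depending on that set alone. We then show that, at nearly all points of any rich line, the size of the slope is a ratio of two listed distances. So $b$ and $az$ nearly determine $v_p(z)$. Since $b$ is independent of $a$ and $z$, the product $az$ alone nearly determines $v_p(z)$. Doing this for all primes dividing $z$ shows that a typical product has few factorizations.

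Only typical pairs enter the argument, so the example in \cite{BW} is no obstruction. We use neither the Szemer\'edi--Trotter theorem nor the subspace theorem. Valuations have been used in the sum-product problem since the work of Chang \cite{Ch}; see also \cite{PZ}. The separation of common and rare primes appears in \cite{HRSZ,ABP}. Our lists were suggested by the heavy-path decomposition of trees \cite{SlT}.

Section~\ref{sEnt} deduces the lower bounds from a theorem on rich lines and two entropy lemmas. The theorem is proved in Section~\ref{sLists} and the lemmas in Section~\ref{sRare}. Section~\ref{sEx} contains the constructions for Theorem~\ref{tS}.

\medskip
\noindent{\bf Notations.} Logarithms are to base $2$, and $C$ is an absolute constant that may change from line to line. We write $U\lesssim V$ for $U\le CV$. Random variables take finitely many values, and $H$ denotes Shannon entropy.

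\medskip
\noindent{\bf Use of AI.} The proofs and the text of this paper were produced by an AI system.

\section{Lower bounds via entropy}\label{sEnt}

Call an absolute value $\|\cdot\|$ on a field $\F$ \emph{admissible} if it is either non-archimedean or of the form $\|x\|=|\iota(x)|$ for an embedding $\iota:\F\to\CC$. The \emph{scale} of $x\in\F^\times$ is $\log\|x\|$ in the first case and $\lfloor\log\|x\|\rfloor$ in the second. Given $r$ admissible absolute values, we write $\tau(x)\in\R^r$ for the vector of scales.

Our main tool is the following statement.

\begin{thm}\label{tL}
Fix $r$ admissible absolute values on $\F$, and let $0<\theta\le1$. To every finite set $U\subset\F$ and every $u\in U$ one can assign a list $\cL(U,u)\subset\R^r$, with
\[
|\cL(U,u)|\le2^{24r/\theta}|U|^\theta,
\]
so that the following holds. If $U,V\subset\F$ are finite and $\ell\subset\F^2$ is a line of slope $\lambda\in\F^\times$, then
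\begin{equation}\label{eList}
\tau(\lambda)\in\cL(V,v)-\cL(U,u)
\end{equation}
for all but at most $2^{13r}(|U||V|)^\theta$ points $(u,v)\in\ell\cap(U\times V)$.
\end{thm}

It implies an almost linear incidence bound, which may be compared with the bound of Schwartz \cite{Sc} for unit distances with directions in a group of small rank.

\begin{cor}
Let $P\subset\CC^2$ be finite, with $|P|\ge2$. Let $\mathcal M$ be a finite set of lines whose slopes are nonzero rationals composed of $r\ge1$ given primes. Then the number of incidences between $P$ and $\mathcal M$ is at most $2^{C\sqrt{r\log|P|}}(|P|+|\mathcal M|)$.
\end{cor}

\begin{proof}
This is trivial if $r>\log|P|$. Otherwise apply Theorem~\ref{tL} to the coordinate projections $U,V$ of $P$, with $\theta=\sqrt{r/\log|P|}$ and extensions of the $r$ given $p$-adic absolute values. Each line has at most $2^{C\sqrt{r\log|P|}}$ incidences violating \eqref{eList}. Each point has at most $2^{C\sqrt{r\log|P|}}$ incidences satisfying it, because $\tau(\lambda)$ determines $\lambda$ up to sign.
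\end{proof}

The next result shows that, when $A$ has a small sumset, a product nearly determines the scales of its factors.

\begin{prop}\label{pScale}
Let $1\le r\le n$, and fix at most $r$ admissible absolute values on $\F$. Let $A,B\subset\F^\times$ be nonempty sets of size at most $2^n$, and let $d\in\F^\times$. Suppose that
\begin{equation}\label{eSmall}
\min\{|A+B|,|(A+d)B|\}\le2^{-19\sqrt{rn}}|A||B|.
\end{equation}
Let $X$ be uniform on $A$, and let $Z$ be independent of $X$ and take at most $2^n$ values, all in $\F^\times$. Then
\[
H(\tau(Z)\mid XZ)\le54\sqrt{rn}.
\]
\end{prop}

\begin{proof}
Let $Y$ be uniform on $B$ and independent of $(X,Z)$. Put $(\alpha,\beta)=(Y,X)$ if the minimum in \eqref{eSmall} is $|A+B|$, and $(\alpha,\beta)=(dY,XY)$ otherwise. In both cases $(\alpha,\beta)$ determines $(X,Y)$, and $T=\alpha+\beta$ takes at most $2^{-19\sqrt{rn}}|A||B|$ values. The point $(\alpha,Z\beta)$ is a function of $(Y,XZ)$, and it lies on the line
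\[
y=Z(T-x),
\]
whose slope has scale vector $\tau(Z)$.

Let $U$ and $V$ be the sets of values of $\alpha$ and $Z\beta$, so that $|U||V|\le2^{4n}$. Apply Theorem~\ref{tL} with $\theta=\sqrt{r/n}$. The set
\[
\mathcal D=\cL(V,Z\beta)-\cL(U,\alpha)
\]
is determined by $(Y,XZ)$ and has at most $2^{48r/\theta+4\theta n}=2^{52\sqrt{rn}}$ elements.

For fixed values of $Z$ and $T$, different pairs $(X,Y)$ give different points of the same line. Hence at most $2^{13r+4\theta n}\le2^{17\sqrt{rn}}$ of these pairs have $\tau(Z)\notin\mathcal D$. Summing over the values of $T$, we get
\[
\PP(\tau(Z)\notin\mathcal D)\le2^{-2\sqrt{rn}}\le1/n.
\]
Conditioning on whether this event occurs gives
\[
H(\tau(Z)\mid Y,XZ)\le1+52\sqrt{rn}+\tfrac1n\cdot n\le54\sqrt{rn}.
\]
Since $Y$ is independent of $(X,Z)$, the left side equals $H(\tau(Z)\mid XZ)$.
\end{proof}

An algebraic number is nearly determined by its scales.

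\begin{lm}\label{lUnit}
Let $[K:\Q]=m$. At most $36^m$ elements $z\in K^\times$ have prescribed values of $v_\p(z)$ for all $\p$ and of $\lfloor\log|\iota(z)|\rfloor$ for all $m$ embeddings $\iota:K\to\CC$.
\end{lm}

\begin{proof}
Dividing by one such element, we obtain algebraic integers all of whose conjugates have modulus less than $2$. Cut the square $[-2,2]^2\subset\CC$ into $36$ squares of diameter less than $1$. If two of these algebraic integers lie in the same square under every embedding, then their difference has norm of modulus less than $1$, so it is zero.
\end{proof}

We also need two facts about sums of independent random vectors. They will be applied to vectors of valuations, and are proved in Section~\ref{sRare}.

\begin{lm}\label{lSupp}
Let $\xi,\zeta$ be independent random vectors in $\R^M$. Suppose that $\zeta$ always has at most $k$ nonzero coordinates. Then
\[
H(\operatorname{supp}\zeta\mid\xi+\zeta)\le4\sqrt{k(H(\xi)+k)}.
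\]
\end{lm}

\begin{lm}\label{lRare}
Let $\xi,\zeta$ be independent, identically distributed random vectors in $\R^M$, and let $0<\delta<1$. Suppose that $\PP(\xi_i\ne0)\le\delta$ for every $i$. Then
\[
H(\zeta\mid\xi+\zeta)\le\frac{14H(\xi)}{\log(1/\delta)}.
\]
\end{lm}

In the proofs below, $\F$ is the subfield of $\CC$ generated by the number field $K$ and the finitely many other numbers involved. Every embedding of $K$ into $\CC$ extends to $\F$, and every $v_\p$ extends to a real-valued valuation on $\F$. We fix such extensions. For a finite set $S$ of prime ideals, $\tau_S$ denotes the scale vector for the $m=[K:\Q]$ embeddings together with the absolute values $2^{-v_\p(\cdot)}$, $\p\in S$.

If $X$ and $Z$ are independent and uniform on $A,G\subset\CC^\times$, then $(XZ,Z)$ determines $(X,Z)$. Therefore
\begin{equation}\label{eProd}
\log|AG|\ge H(XZ)=\log(|A||G|)-H(Z\mid XZ).
\end{equation}

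\begin{proof}[Proof of Theorem~\ref{tD}]
Put $n=\log N$. We may assume $k\le n$, since otherwise $\Lambda\ge N$ and (i) is trivial. Suppose that (ii) fails. Then \eqref{eSmall} holds with $r=k$ and some $d\ne0$. Let $K$ be a field witnessing that $G$ is $k$-sparse. Take $X,Z$ as in \eqref{eProd}, and consider the random set
\[
\Sigma=\{\p:v_\p(Z)\ne0\}.
\]
Apply Lemma~\ref{lSupp} to $\xi=(v_\p(X))_\p$ and $\zeta=(v_\p(Z))_\p$, where $\p$ runs over the finitely many primes occurring in $G$. This gives
\[
H(\Sigma\mid XZ)\le4\sqrt{2kn}.
\]
Conditionally on $\Sigma=S$, the variable $X$ is still uniform on $A$ and independent of $Z$. Also $m+|S|\le k$. Applying Proposition~\ref{pScale} for each $S$ and averaging, we obtain
\[
H(\tau_\Sigma(Z)\mid XZ,\Sigma)\le54\sqrt{kn}.
\]
By Lemma~\ref{lUnit}, the pair $(\Sigma,\tau_\Sigma(Z))$ leaves at most $36^m$ possibilities for $Z$. Hence
\[
H(Z\mid XZ)\le(4\sqrt2+54+\log36)\sqrt{kn}\le65\sqrt{kn},
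\]
and (i) follows from \eqref{eProd}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{tZ} and~\ref{tK}]
A set as in Theorem~\ref{tZ} is $(k+1)$-sparse, so it suffices to prove Theorem~\ref{tK}.

(i) Put $\Lambda=2^{65h\sqrt{k\log N}}$. If $|A+jA|\ge N|jA|/\Lambda$ for all $1\le j<h$, then $|hA|\ge N^h/\Lambda^{h-1}$. Otherwise, take $j$ for which this fails, and let $B$ be a translate of $jA$ avoiding $0$. For $1\le i<h$, the set $G=A^{(i)}$ is $hk$-sparse, and $A,B,G$ have at most $N^h$ elements. Theorem~\ref{tD} gives $|A^{(i+1)}|\ge N|A^{(i)}|/\Lambda$ for each such $i$. Hence $|A^{(h)}|\ge N^h/\Lambda^{h-1}$.

(ii) Let $A'=(A+d)\setminus\{0\}$, so that $|A'|\ge N/2$. Apply Theorem~\ref{tD} to the triple $(A,A',A)$.

(iii) Apply Theorem~\ref{tD} to the triple $(A',A',A)$ with the shift $-d$. Both $A'A$ and $(A'-d)A'$ are subsets of $A(A+d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tP}]
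Put $n=\log N$. We may assume that $r\le n$, and that the set in question, $A+A$ or $(A+d)(A+d)$, has at most $2^{-20\sqrt{rn}}N^2$ elements. Then \eqref{eSmall} holds with $B=A$ or with $B=(A+d)\setminus\{0\}$.

Let $X,Z$ be independent and uniform on $A$. Use Proposition~\ref{pScale} for $\tau_S(Z)$, Lemma~\ref{lRare} for the valuations at primes outside $S$, and then Lemma~\ref{lUnit}. We get
\[
H(Z\mid XZ)\le54\sqrt{rn}+\frac{14n}{\log(1/\delta)}+m\log36
\le60\sqrt{rn}+\frac{14n}{\log(1/\delta)}.
\]
Now apply \eqref{eProd}.
\end{proof}

\begin{rmk}
Taking $G=A$ and $B=aA$ with $a\in A$ in Theorem~\ref{tD} gives $|AA+A|\ge N^2/\Lambda$ for $k$-sparse $A$. For rational sets with $k=o(\log N/\log\log N)$, the bound $|AA+A|\ge N^{2-o(1)}$ was proved in \cite{ABP}.
\end{rmk}

\section{Slopes of rich lines via lists}\label{sLists}

This section proves Theorem~\ref{tL}. Put $\eta=2^{-17/\theta}$. In Steps 1 and 2 there is a single admissible absolute value, with scale $\tau$.

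\medskip
\noindent{\bf Step 1. Cells and popular scales.}
In the non-archimedean case, a \emph{cell} is a closed ball of radius at least $0$. In the archimedean case we regard $\F$ as a subfield of $\CC$, and a cell is a half-open dyadic square. In both cases the whole space is also a cell. Two cells that meet are nested, and each point of a finite set is isolated by some cell.

For $u\in U$ and an integer $i\ge0$, let $U_i(u)$ be the largest set of the form $U\cap Q$ that has at most $2^i$ elements, where $Q$ is a cell containing $u$. Then
\begin{equation}\label{ePart}
u'\in U_i(u)\quad\Longrightarrow\quad U_i(u')=U_i(u).
\end{equation}
Indeed, maximality gives first $U_i(u)\subset U_i(u')$, and then the reverse inclusion.

Call $s\in\R$ a \emph{popular scale} for $u$ in $U$ if
\[
\#\{u'\in U\setminus\{u\}:\tau(u'-u)=s\}\ge\eta|U|/4.
\]
Let $\cP(U,u)$ consist of the numbers $s-1,s,s+1$ with $s$ popular. Clearly
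\begin{equation}\label{ePop}
|\cP(U,u)|\le12/\eta.
\end{equation}

\medskip
\noindent{\bf Step 2. One absolute value.}
We pass to a part of the line on which the scale of the slope can be read off, while keeping the line rich relative to the smaller grid.

\begin{lm}\label{lOne}
Let $\ell$ be a line of slope $\lambda\in\F^\times$, let $t\ge1$, and let $F\subset\ell\cap(U\times V)$ satisfy $|F|>2^{13}t(|U||V|)^\theta$. Then there are integers $0\le i\le\lceil\log|U|\rceil$ and $0\le j\le\lceil\log|V|\rceil$, sets $U',V'$, and a subset $F'\subset F$ with
\[
|F'|>t(|U'||V'|)^\theta,
\]
such that every $(u,v)\in F'$ satisfies $U_i(u)=U'$, $V_j(v)=V'$ and
\begin{equation}\label{eOne}
\tau(\lambda)\in\cP(V',v)-\cP(U',u).
\end{equation}
\end{lm}

\begin{proof}
Among cells $Q$ meeting $U$ and $R$ meeting $V$, choose a pair maximizing
\[
\frac{|F\cap(Q\times R)|}{(|U\cap Q||V\cap R|)^\theta}.
\]
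Write $F_0=F\cap(Q\times R)$, $U_0=U\cap Q$ and $V_0=V\cap R$. Comparison with the whole space gives
\begin{equation}\label{eF0}
|F_0|>2^{13}t(|U_0||V_0|)^\theta\ge2^{13}.
\end{equation}
Suppose that cells $Q',R'$ satisfy $|F_0\cap(Q'\times R')|\ge2^{-17}|F_0|$. Comparison with the cells $Q\cap Q'$ and $R\cap R'$ gives $|U_0\cap Q'||V_0\cap R'|\ge\eta|U_0||V_0|$. Consequently
\begin{equation}\label{eHeavy}
|U_0\cap Q'|\ge\eta|U_0|\qquad\text{and}\qquad|V_0\cap R'|\ge\eta|V_0|.
\end{equation}

Take $i=\lceil\log|U_0|\rceil$ and $j=\lceil\log|V_0|\rceil$. For $u\in U_0$ we have $U_0\subset U_i(u)$. By \eqref{ePart}, the set $U'=U_i(u)$ does not depend on $u\in U_0$, and $|U'|\le2|U_0|$. Thus $s$ is popular for $u$ in $U'$ as soon as $\tau(u'-u)=s$ for at least $\eta|U_0|/2$ elements $u'\in U_0$. Define $V'$ in the same way. By \eqref{eF0}, it now suffices to prove \eqref{eOne} for at least half of the points of $F_0$.

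Write $\ell$ as the graph of $\phi(x)=\lambda x+\mu$. Let $I$ be the set of first coordinates of $F_0$, so that $|I|=|F_0|$.

\smallskip
\emph{The non-archimedean case.}
Among closed balls centered in $I$ and containing at least $|I|/4$ points of $I$, let $Q'$ have the least radius $\rho$. By \eqref{eF0}, $\rho>0$. The set $R'=\phi(Q')$ is a closed ball of radius $\|\lambda\|\rho$, and \eqref{eHeavy} holds.

The ball $Q'$ is partitioned into open balls of radius $\rho$. By minimality, each of them contains fewer than $|I|/4$ points of $I$. At most one contains more than half of $U_0\cap Q'$. At most one has an image under $\phi$ containing more than half of $V_0\cap R'$. Remove from $I$ the points in these balls. At least half of $I$ remains. Let $u$ be a remaining point and $v=\phi(u)$.

If $u\in Q'$, then at least half of $U_0\cap Q'$ is at distance exactly $\rho$ from $u$, and at least half of $V_0\cap R'$ is at distance exactly $\|\lambda\|\rho$ from $v$. If $u\notin Q'$, then all of $Q'$ is at one distance $\rho'$ from $u$, and all of $R'$ is at distance $\|\lambda\|\rho'$ from $v$. In either case \eqref{eHeavy} shows that the two scales are popular. Their difference is $\tau(\lambda)$.

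\smallskip
\emph{The archimedean case.}
Among closed discs in $\CC$ containing at least $2^{-13}|I|$ points of $I$, choose a disc $D$ of least radius $\rho$, and let $z$ be its center. Again $\rho>0$. The concentric disc of radius $21\rho$ is covered by $3600$ discs of radius $\rho/2$, each containing fewer than $2^{-13}|I|$ points of $I$. So at least half of the points $u\in I$ satisfy $|u-z|>21\rho$.

Cover $D$ by at most four dyadic squares with side in $(2\rho,4\rho]$. Cover $\phi(D)$ by at most four dyadic squares with side in $(2|\lambda|\rho,4|\lambda|\rho]$. Some pair $Q',R'$ of these squares satisfies $|F_0\cap(Q'\times R')|\ge2^{-17}|F_0|$, and hence \eqref{eHeavy}. The square $Q'$ lies within $7\rho$ of $z$, and $R'$ lies within $7|\lambda|\rho$ of $\phi(z)$.

Let $u\in I$ with $\rho':=|u-z|>21\rho$, and let $v=\phi(u)$. All distances from $u$ to $Q'$ lie in $(2\rho'/3,4\rho'/3)$, so they have at most two scales. One of these, say $s$, is popular for $u$ in $U'$. Likewise there is a popular scale $s'$ for $v$ in $V'$ coming from a distance in $(2|\lambda|\rho'/3,4|\lambda|\rho'/3)$. Then $\bigl|s'-s-\log|\lambda|\bigr|<2$. The integers $\tau(\lambda)$ and $s'-s$ therefore differ by at most $2$, which gives \eqref{eOne}.
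\end{proof}

\medskip
\noindent{\bf Step 3. Several absolute values.}
Let $\tau=(\tau_1,\dots,\tau_r)$. We define the lists $\cL=\cL_r$ by induction on $r$. The list $\cL_0(U,u)$ consists of the empty vector. For $r\ge1$, put
\[
\cL_r(U,u)=\bigcup_{0\le i\le\lceil\log|U|\rceil}\cL_{r-1}(U_i(u),u)\times\cP(U_i(u),u),
\]
where $U_i(u)$ and $\cP$ refer to the $r$th absolute value. Since $1-2^{-\theta}\ge\theta/2$,
\[
\sum_{0\le i\le\lceil\log|U|\rceil}|U_i(u)|^\theta\le\frac{(2|U|)^\theta}{1-2^{-\theta}}\le\frac4\theta|U|^\theta.
\]
By \eqref{ePop} and induction,
\[
|\cL_r(U,u)|\le\Bigl(\frac{48}{\eta\theta}\Bigr)^r|U|^\theta\le2^{24r/\theta}|U|^\theta.
\]

It remains to show that every $F\subset\ell\cap(U\times V)$ with $|F|>2^{13r}(|U||V|)^\theta$ contains a point satisfying \eqref{eList}. This is trivial for $r=0$. For $r\ge1$, apply Lemma~\ref{lOne} to the $r$th absolute value, with $t=2^{13(r-1)}$. The induction hypothesis applies to $F'\subset\ell\cap(U'\times V')$. It gives a point $(u,v)\in F'$ with
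\[
(\tau_1(\lambda),\dots,\tau_{r-1}(\lambda))\in\cL_{r-1}(V',v)-\cL_{r-1}(U',u).
\]
The same point satisfies \eqref{eOne} for $\tau_r$, and $U'=U_i(u)$, $V'=V_j(v)$. Hence it satisfies \eqref{eList}. This proves Theorem~\ref{tL}.\qed

\section{Estimates for rare primes}\label{sRare}

We prove Lemmas~\ref{lSupp} and~\ref{lRare} by revealing one coordinate at a time. The following estimate treats a single coordinate.

\begin{lm}\label{lBit}
Let $x,z$ be independent real random variables, and let $c\in\R$. Put $a=\PP(x\ne c)$ and $b=\PP(z\ne0)$, and let $\sigma$ be the indicator of $z\ne0$. Then $H(\sigma\mid x+z)\le4\sqrt{ab}$.
\end{lm}

\begin{proof}
Let $\psi$ be the indicator of $x+z\ne c$, and put $p_{ij}=\PP(\sigma=i,\psi=j)$. Then $p_{01}\le a$, $p_{11}\le b$ and $p_{10}\le ab$. We use the standard fact that a bit with mean $q$ has entropy at most $2\sqrt{q(1-q)}$. It gives
\[
H(\sigma\mid x+z)\le H(\sigma\mid\psi)\le2\sqrt{p_{00}p_{10}}+2\sqrt{p_{01}p_{11}}\le4\sqrt{ab}.\qedhere
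\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lSupp}]
Let $\sigma_i$ be the indicator of $\zeta_i\ne0$. Let $\Phi_i$ record $\sigma_1,\dots,\sigma_{i-1}$, together with the values $\xi_j$ for those $j<i$ with $\sigma_j=0$. Then $\Phi_i$ is determined by $\xi+\zeta$ and $\sigma_1,\dots,\sigma_{i-1}$. Each value of $\Phi_i$ is the intersection of an event about $\xi$ with an event about $\zeta$. So $\xi$ and $\zeta$ are independent given $\Phi_i$.

Given the value of $\Phi_i$, let $c_i$ be a most likely value of $\xi_i$. Let $a_i$ and $b_i$ be the conditional probabilities of $\xi_i\ne c_i$ and of $\sigma_i=1$, and let $H_i$ be the entropy of the conditional law of $\xi_i$. Then
\[
H_i\ge-\log(1-a_i)\ge a_i.
\]
By the chain rule,
\[
H(\xi)\ge H(\Phi_{M+1}\mid\zeta)=\sum_i\E[(1-\sigma_i)H_i]\ge\sum_i\E a_i-k.
\]
Also $\sum_i\E b_i\le k$. Lemma~\ref{lBit} and the Cauchy--Schwarz inequality now give
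\[
H(\sigma\mid\xi+\zeta)\le\sum_iH(\sigma_i\mid\xi_i+\zeta_i,\Phi_i)
\le4\sum_i\E\sqrt{a_ib_i}\le4\sqrt{k(H(\xi)+k)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lRare}]
Put $\gamma=\sqrt\delta$. Condition on the values of $\xi_j$ and $\zeta_j$ for $j<i$. Under this conditioning $\xi_i$ and $\zeta_i$ are independent. Let $H_i,H_i'$ be their entropies, let $a_i,a_i'$ be the probabilities that they are nonzero, and let $e_i$ be the entropy of $\zeta_i$ given $\xi_i+\zeta_i$. The chain rule gives
\[
H(\zeta\mid\xi+\zeta)\le\sum_i\E e_i,\qquad\sum_i\E H_i=\sum_i\E H_i'=H(\xi).
\]

We always have $e_i\le\min\{H_i,H_i'\}$. Suppose that $a_i,a_i'\le\gamma$. First reveal whether $\zeta_i=0$, and reveal $\xi_i$ if it is not. Lemma~\ref{lBit} and the bound $H_i\ge a_i\log(1/a_i)$, with its analogue for $H_i'$, give
\[
e_i\le2(a_i+a_i')+a_i'H_i\le\frac{2(H_i+H_i')}{\log(1/\gamma)}+\gamma H_i.
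\]
So in all cases
\[
e_i\le\frac{2(H_i+H_i')}{\log(1/\gamma)}+\gamma H_i+H_i'\mathbf 1_{a_i>\gamma}+H_i\mathbf 1_{a_i'>\gamma}.
\]
The pairs $(a_i,H_i)$ and $(a_i',H_i')$ are independent. By Markov's inequality, each of the events $a_i>\gamma$ and $a_i'>\gamma$ has probability at most $\gamma$. Summing over $i$ and using $\gamma\log(1/\gamma)\le1$, we obtain
\[
H(\zeta\mid\xi+\zeta)\le\Bigl(\frac4{\log(1/\gamma)}+3\gamma\Bigr)H(\xi)\le\frac{14H(\xi)}{\log(1/\delta)}.\qedhere
\]
\end{proof}

\section{Examples and counterexamples}\label{sEx}

\subsection{Two prime factors}
As in \cite{BW}, we multiply a geometric progression by an additively structured set. Here the latter consists of primes whose binary expansions, after a common shift, have few ones.

\begin{proof}[Proof of Theorem~\ref{tS}(i)]
Let $L$ be a large even integer, and put $M=2^{L/2}$ and $J=LM$. Let $W$ be the set of integers in $[0,2^J)$ with exactly $L$ ones in binary. By Chebyshev's estimate, for each $w\in W$ there are $\gtrsim2^J/J$ integers $t$ with $|t|\le2^J$ such that $w+t$ is an odd prime. So for some $t$, the set $P$ of odd primes in $W+t$ has size $\gtrsim|W|/J$. Define
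\[
A=\{2^ip:0\le i<M,\ p\in P\}.
\]
Then
\[
N=M|P|\gtrsim\frac1L\binom JL\gtrsim\frac{J^L}{L\cdot L!},\qquad\log N\le\log M+L\log J\le L^2.
\]
For the product set,
\[
|AA|\le2M|P|^2=2^{1-L/2}N^2.
\]
Every element of $A+A$ has the form $(2^i+2^j)t+(2^iw+2^jw')$ with $w,w'\in W$. The second bracket is less than $2^{J+M}$ and has at most $2L$ ones in binary. Since $(J+M)^{2L}\le e^2J^{2L}$,
\[
|A+A|\le M^2\sum_{s\le2L}\binom{J+M}{s}\lesssim\frac{M^2J^{2L}}{(2L)!}
\lesssim\frac{M^2L^2}{\binom{2L}{L}}N^2\lesssim L^32^{-L}N^2.
\]
Both sets therefore have size $\lesssim2^{-L/2}N^2$, and $L\ge\sqrt{\log N}$.
\end{proof}

\subsection{Fields of large degree}
We use the following result of Bloom, Sawin, Schildkraut and Zhelezov \cite[Theorem 1.2 and the proof of Lemma 4.1]{BSSZ}.

\begin{lm}\label{lB}
There are an absolute constant $C_1$ and totally real fields $K$ of arbitrarily large degree $m$ with the following property. For every $R\ge2$ there is a set $A$ of nonzero algebraic integers in $K$, all of whose conjugates have modulus at most $C_1R$, such that
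\[
R^m\le|A|\le(C_1R)^m,\qquad|A+A|\le C_1^m|A|,\qquad|AA|\le2^{-m}|A|^2.
\]
\end{lm}

\begin{proof}[Proof of Theorem~\ref{tS}(ii)]
Take $A$ from Lemma~\ref{lB}, with $R\ge2C_1$ large and fixed and $m\to\infty$. Then
\[
\max\{|A+A|,|AA|\}\le2^{-m}N^2\le N^{2-1/\log(C_1R)}.
\]
Put $T=\sqrt{\log R}$. At most $mT$ prime ideals of $K$ have norm at most $T$. Each $a\in A$ has norm of modulus at most $(C_1R)^m$, so at most $m\log(C_1R)/\log T$ other prime ideals divide it. Hence
\[
m+\omega_K(a)\lesssim\frac{m\log R}{\log\log R}\le\frac{\log N}{\log\log R}.
\]
Thus $A$ is $(\delta\log N)$-sparse once $R$ is large enough in terms of $\delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABP} R. Agrawal, T. F. Bloom and G. Petridis, \emph{More on the sum-product problem for integers with few prime factors}, arXiv:2512.04931.

\bibitem{BW} A. Balog and T. D. Wooley, \emph{A low-energy decomposition theorem}, Q. J. Math. 68 (2017), 207--226.

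\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{Ch} M.-C. Chang, \emph{The Erd\H{o}s--Szemer\'edi problem on sum set and product set}, Ann. of Math. 157 (2003), 939--957.

\bibitem{Cu} A. Cushman, \emph{A note on the sum-product problem and the convex sumset problem}, preprint, 2025.

\bibitem{E} G. Elekes, \emph{On the number of sums and products}, Acta Arith. 81 (1997), 365--367.

\bibitem{ES} P. Erd\H{o}s and E. Szemer\'edi, \emph{On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.

\bibitem{FHZ} S. Fang, D. He and X. Zhu, \emph{Products of translates: bounds and constructions}, arXiv:2611.30174.

\bibitem{HRSZ} B. Hanson, M. Rudnev, I. Shkredov and D. Zhelezov, \emph{The sum-product problem for integers with few prime factors}, Compos. Math. 161 (2025), no. 3.

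\bibitem{LC} H. Lemley and D. Chew, \emph{The sum-product conjecture holds for fixed-field lattice product constructions}, arXiv:2610.26737.

\bibitem{PZ} D. P\'alv\"olgyi and D. Zhelezov, \emph{Query complexity and the polynomial Freiman--Ruzsa conjecture}, Adv. Math. 392 (2021).

\bibitem{RSW} O. Roche-Newton, C. Schildkraut and A. Warren, \emph{More sum-product type counterexamples: products with shifts and $AA+A$}, arXiv:2606.24583.

\bibitem{Sc} R. Schwartz, \emph{Using the subspace theorem to bound unit distances}, arXiv:1211.4948.

\bibitem{SlT} D. D. Sleator and R. E. Tarjan, \emph{A data structure for dynamic trees}, J. Comput. System Sci. 26 (1983), 362--391.

\bibitem{So} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. 222 (2009), 402--408.

\bibitem{SW} S. Stevens and A. Warren, \emph{On sum sets and convex functions}, Electron. J. Combin. 29 (2022).

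\bibitem{ZWZ} K. Zhang, Y. Wang and Y. Zeng, \emph{A refined sum-product estimate via higher energies}, arXiv:2609.25711.

\bibitem{ZZW} K. Zhang, Y. Zeng and Y. Wang, \emph{Near-quadratic sum-product estimates in fixed number fields}, arXiv:2610.36930.

\end{thebibliography}

\end{document}
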